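# Return to equilibrium and steady states at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite quantum system is coupled linearly to free Bose reservoirs at positive temperatures. Under mild conditions on the reservoirs, we prove that it forgets its initial state if and only if its Hamiltonian and coupling operators act irreducibly. No parameter is small, and no Fermi Golden Rule condition is imposed. This gives return to equilibrium, a unique attracting nonequilibrium steady state, and a unique limit cycle under periodic driving. In particular, the spin–boson model returns to equilibrium for every nonzero coupling and tunnelling and every positive temperature, in the sub-Ohmic, Ohmic and super-Ohmic cases. For exponentially decaying reservoir correlations we prove exponential relaxation and, when the spectral densities are positive, strict positivity of entropy production.

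## 1. Introduction

Abou Salem [1] derives the laws of thermodynamics for a small system coupled to reservoirs. The derivation rests on one dynamical fact: the coupled system converges to an equilibrium, steady or periodic state that does not depend on its initial state. For a finite-level system this fact has been proved only perturbatively.

**Previous results.**

- At sufficiently small coupling, under a Golden Rule condition, return to equilibrium was proved by Jakšić–Pillet [2], Bach–Fröhlich–Sigal [3], Dereziński–Jakšić [4], Fröhlich–Merkli [5] and De Roeck–Kupiainen [6]. See [7] for a recent account.
- In the same regime, steady states and strictly positive entropy production were obtained in [8] for fermionic and in [9] for bosonic reservoirs. Limit cycles for fermionic reservoirs were obtained in [1].
- At arbitrary coupling, Könenberg, Merkli and Song [10] proved return to equilibrium for the spin–boson model with sufficiently small tunnelling. Møller [11] obtained structural results on the Liouvillean, but not return to equilibrium. The lack of a general strong-coupling theory is noted in [12].
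- Non-perturbative results exist for classical systems [13, 14].

**New results.** For bosonic reservoirs we remove the small parameter. Theorem 1 gives a necessary and sufficient algebraic condition for relaxation. To our knowledge it is new even at weak coupling, since the spectral density may vanish near every Bohr frequency. Theorem 2 gives exponential relaxation, and Theorem 3 the strict second law, both at every coupling.

We do not treat zero temperature or fermionic reservoirs, and our rates are not explicit.

**Method.** A coherent displacement of a reservoir acts on the system as a classical control. At positive temperature, a fixed displacement applied at a random late time is almost undetectable, however large it is. We construct a random control that erases the memory of the system. Since it cannot be detected, the uncontrolled system must lose its memory too.

Control arguments for ergodicity are familiar in classical models [14]. Our controls use dynamical decoupling [15] and the Zeno effect [16]. Section 7 uses an auxiliary evolution in the spirit of [2, 17]. The reduction of strict positivity to the absence of normal invariant states is from [8].

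## 2. Setting and results

**The system.** Let $H(t)$ be a continuous, $P$-periodic Hermitian $d\times d$ matrix, possibly constant. Let $u(t,s)$ be its propagator and $u(t)=u(t,0)$. The coupling operators $G_1,\dots,G_n$ are Hermitian with $\|G_\alpha\|\le1$. Coupling constants are absorbed in the form factors. We write $\operatorname{tr}$ for the normalized trace on $M_d$.

**The reservoirs.** The one-particle space is a finite sum $\mathfrak h=\bigoplus_j\mathfrak h_j$. The energy $\omega=\bigoplus\omega_j\ge0$ has purely absolutely continuous spectrum. The inverse temperatures are $\beta=\bigoplus\beta_j$, with $0<\beta_j<\infty$. Put $\mathfrak d=\operatorname{Dom}\omega^{-1/2}$ and $f_t=e^{it\omega}f$. Each form factor $g_\alpha\in\mathfrak d\cap\operatorname{Dom}\omega$ lies in one of the $\mathfrak h_j$.

We use the Araki–Woods representation (see [4, 7]). Let $\mathfrak k=\mathfrak h\oplus\bar{\mathfrak h}$. On the Fock space $\Gamma(\mathfrak k)$, let $\Omega$ be the vacuum, $\mathbf N$ the number operator and $\Phi$ the Segal field, so that $[\Phi(k),\Phi(k')]=i\operatorname{Im}\langle k,k'\rangle$. With $\varrho=(e^{\beta\omega}-1)^{-1}$, put
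$$f^\beta=\sqrt{1+\varrho}\,f\oplus\overline{\sqrt\varrho\,f},\qquad W(f)=e^{i\Phi(f^\beta)}\qquad(f\in\mathfrak d).$$
The $W(f)$ generate a factor $\mathcal M_R$. The vector $\Omega$ is cyclic and separating for it and defines the thermal state $\rho_R$. The free Liouvillean $\mathcal L=\sum_j\mathcal L_j=d\Gamma(\omega\oplus-\bar\omega)$ is absolutely continuous on $\Omega^\perp$. Write $A_t=e^{it\mathcal L}Ae^{-it\mathcal L}$.

The algebra $\mathcal M=M_d\otimes\mathcal M_R$ acts in standard form on $\mathbb C^d\otimes\mathbb C^d\otimes\Gamma(\mathfrak k)$. Let $\Omega_0$ be the vector of $\rho_0=\operatorname{tr}\otimes\rho_R$, and let $\operatorname{tr}_S=\operatorname{tr}\otimes\operatorname{id}$.

**The dynamics.** Put $\xi_\alpha(t)=\Phi(g_{\alpha,t}^\beta)$. Let $U(t,s)$ be the propagator of
$$\mathbf H(t)=H(t)+G\cdot\xi(t),\qquad\text{and put}\qquad\tau^t(A)=U(t,0)^*A_tU(t,0).$$
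Then $\tau^{t+P}=\tau^P\tau^t$. For constant $H$ this is the usual Pauli–Fierz dynamics.

For $k\in\mathfrak k$ define $F_k:\mathbb R\to\mathbb R^n$ by $F_{k,\alpha}(t)=\operatorname{Im}\langle k,g_{\alpha,t}^\beta\rangle$. Then
$$e^{-i\Phi(k)}\xi(t)e^{i\Phi(k)}=\xi(t)+F_k(t).\tag{1}$$
Write $F_f=F_{f^\beta}$ and $\mathfrak d_1=\{f\in\mathfrak d:F_f\in L^1\}$. Let $\mathcal O_0$ be the $*$-algebra generated by $M_d$, the $W(f)$ with $f\in\mathfrak d_1$, and all $U(t,s)_r$. It is invariant under $\tau^t$. Its norm closure $\mathcal O$ is the algebra of observables.

**Hypotheses.** The response function is $\chi_{\alpha\gamma}(t)=\operatorname{Im}\langle g_\gamma,e^{it\omega}g_\alpha\rangle$. It has one block for each reservoir. For a reservoir with a single coupling, $\chi(t)=\int_0^\infty J(\omega)\sin\omega t\,d\omega$, where $J$ is the spectral density. For the values of $F$ and $\chi$, $|\cdot|$ is the sum of the moduli of the entries.

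- **(M) Memory.** For each reservoir, either $\int|t||\chi(t)|\,dt<\infty$, or the reservoir has a single coupling and, for some $s\in(0,1]$ and $c>0$,
$$|\chi(t)|+|t\chi'(t)|\le Ct^{-1-s}\quad(t\ge1),\qquad J(\omega)\ge c\,\omega^s\ \text{ near }0.$$
- **(N) Nondegeneracy.** $\chi*v\ne0$ for every nonzero $v\in C_c^\infty(\mathbb R;\mathbb R^n)$.
- **(I) Irreducibility.** Only scalars commute with all $u(t)^*G_\alpha u(t)$, $t\ge0$.

By (M), $\chi\in L^1$. Since $\hat v$ is entire, (N) holds if each block of $\hat\chi$ is invertible at one frequency. With one coupling per reservoir, (N) says only that the form factors are nonzero.

For constant $H$, (I) is equivalent to $\{H,G_1,\dots,G_n\}'=\mathbb C1$. Indeed, $[H,\cdot]$ is a derivation of the commutant in (I). It is therefore inner, and it vanishes on a maximal abelian subalgebra of that commutant.

For constant $H$ and equal temperatures, a faithful normal $\tau$-KMS state $\rho_\beta$ exists at every coupling [4, 18].

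**Theorem 1.** *Assume (M) and (N).*

*(a) If (I) holds, there is a $\tau^P$-invariant state $\rho_+$ on $\mathcal O$ such that*
$$\lim_{t\to\infty}\big[\rho(\tau^tA)-\rho_+(\tau^tA)\big]=0$$
*for all normal states $\rho$ on $\mathcal M$ and all $A\in\mathcal O$. If $H$ is constant, then $\rho(\tau^tA)\to\rho_+(A)$.*

*(b) If (I) holds, $H$ is constant and the temperatures are equal, then $\rho(\tau^tA)\to\rho_\beta(A)$ for all normal states $\rho$ and all $A\in\mathcal M$.*

*(c) If (I) fails, there are two product states whose reduced density matrices are orthogonal at all $t\ge0$.*

For example, (b) applies to $H=\epsilon\sigma_z-\Delta\sigma_x$, $G=\sigma_z$ and $J(\omega)=\lambda^2\omega^se^{-\omega/\omega_c}$, for all $\lambda,\Delta\ne0$ and $s>0$. Here $\chi(t)$ is a multiple of $\operatorname{Im}(1-i\omega_ct)^{-1-s}$, so (M) holds.

Part (b) also shows that $0$ is the only eigenvalue of the standard Liouvillean, and that it is simple. This is the spectral hypothesis of the isothermal theorem [1, Theorem 7.3].

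The next two results use a condition that implies (M).

- **(E)** The correlations $C_{\alpha\gamma}(t)=\langle\Omega,\xi_\alpha(t)\xi_\gamma(0)\Omega\rangle$ decay exponentially.

An example is $J(\omega)=\lambda^2\omega e^{-\omega^2}$. For a product state $\rho=\rho_S\otimes\rho_R$, the heat current into reservoir $j$ is
$$\mathcal J_j(t)=-\sum_{\alpha:\,g_\alpha\in\mathfrak h_j}\rho\big(U(t,0)^*G_\alpha\dot\xi_\alpha(t)U(t,0)\big).$$

**Theorem 2.** *Assume (E), (N) and (I). There are $C,c>0$ such that*
$$|\rho(\tau^ta)-\rho_+(\tau^ta)|\le C\|a\|e^{-ct}\qquad(t\ge0)$$
*for all $a\in M_d$ and all $\rho=\rho_S\otimes\rho_R$. Each $\mathcal J_j$ approaches exponentially a $P$-periodic function that does not depend on $\rho_S$.*

Let $Q_j$ be the integral of this function over one period.

**Theorem 3.** *Assume (E) and (I). Suppose that reservoir $j$ has a single coupling $G_j$, with $J_j>0$ on $(0,\infty)$, for every $j$. Suppose also that two different temperatures are in contact: for some $j,k,t,s$,*
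$$\beta_j\ne\beta_k\qquad\text{and}\qquad[u(t)^*G_ju(t),\,u(s)^*G_ku(s)]\ne0.$$
*Then $\sum_j\beta_jQ_j>0$.*

Consider two reservoirs. For constant $H$, the derivative of the expectation of $\mathbf H(t)$ is $-\mathcal J_1-\mathcal J_2$, and this expectation is bounded by (2) below. Hence $Q_1+Q_2=0$, and heat flows strictly from hot to cold. For a periodically driven engine, Theorem 3 says that the efficiency is strictly below Carnot's.

## 3. Preliminaries

We assume (M) from now on. Unless stated otherwise, constants $C$ depend only on the model. Commutators with fields are understood as forms on $\mathcal D=\bigcap_{a>0}\operatorname{Dom}e^{a\mathbf N}$.

An *evolution* over a compact interval $I$ is a finite time-ordered product of two kinds of factors:

- contractions in $M_d$, called *kicks*;
- propagators, over the pieces of a partition of $I$, of Hamiltonians $B_0(t)+B(t)\cdot\xi(t)$, with continuous Hermitian matrices satisfying $\|B_\alpha\|\le1$ for $\alpha\ge1$.

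No bound is imposed on $B_0$. Since $\|\Phi(k)(\mathbf N+1)^{-1/2}\|\le\sqrt2\|k\|$, the Dyson series converge on $\mathcal D$. Evolutions belong to $\mathcal M$ and preserve $\mathcal D$.

Put $\|k\|_+=\|k\|+\|F_k\|_1$. The map $t\mapsto g_{\alpha,t}^\beta$ is bounded and uniformly continuous in this norm. For $\psi\in\mathcal D$ let
$$\|\psi\|_*=\sup\{\|\Phi(k_1)\cdots\Phi(k_p)\psi\|:0\le p\le3,\ \|k_i\|_+\le1\}\le C\|(\mathbf N+1)^{3/2}\psi\|.$$
Every evolution $V$ over $I$ satisfies
$$\|[\Phi(k),V]\|\le\int_I|F_k|,\qquad\|V\psi\|_*\le8\|\psi\|_*.\tag{2}$$
Indeed, by (1), conjugation by $e^{i\Phi(k)}$ adds the bounded term $B\cdot F_k$ to the Hamiltonian. The Dyson series in this term bounds the iterated commutator with $\Phi(k_1),\dots,\Phi(k_p)$ by $\prod_i\int_I|F_{k_i}|$. Commuting three fields through $V$ produces eight terms.

Define $\operatorname{dist}(V,V')=\sup_{\|\psi\|_*\le1}\|(V-V')\psi\|$. By (2) and telescoping, the distance between two concatenations of evolutions is at most eight times the sum of the distances between their pieces.

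Let $A\in\mathcal O_0$. By (2) and the Leibniz rule,
$$\|[\Phi(k),A_t]\|\le p_t(k):=\int|\operatorname{Im}\langle k,f_t^\beta\rangle|\,d\mu_A(f),$$
where $\mu_A$ is a finite measure on a $\|\cdot\|_+$-bounded subset of $\mathfrak d_1$. The Riemann–Lebesgue lemma and dominated convergence give, as $t\to\infty$,
$$p_t(k)\le C_A\|k\|,\qquad p_t(k)\to0,\qquad\int_{-\infty}^0p_t(g_{\alpha,r}^\beta)\,dr\to0.\tag{3}$$
By the first bound, $p_t\to0$ uniformly on compact sets.

**Lemma 4.** *The $W(f)$ with $f\in\mathfrak d_1$ generate $\mathcal M_R$.*

*Proof.* The space $\mathfrak d_1$ contains every $f\in\mathfrak d$ orthogonal to the cyclic subspace of the $g_\alpha$. It also contains $a(\omega)g_\alpha$ for complex $a\in C_c^\infty(0,\infty)$. Indeed, this vector equals $\int v(t)g_{\alpha,t}\,dt$ for a real Schwartz function $v$, and $\chi\in L^1$. These vectors span a dense subspace for the norm $\|f^\beta\|$, in which $W$ is strongly continuous. ∎

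The next lemma is where positive temperature is essential.

**Lemma 5 (a displacement at a random time is undetectable).** *For every normal state $\rho$ and every $h\in\mathfrak d$,*
$$\lim_{N\to\infty}\Big\|\frac1N\sum_{j=N+1}^{2N}\rho\big(W(h_{jP})^*\cdot W(h_{jP})\big)-\rho\Big\|=0.$$

*Proof.* Since $\Omega$ is separating, the functionals $\langle\Omega,\cdot\,\Psi\rangle$ are norm dense in the predual of $\mathcal M_R$. By von Neumann's ergodic theorem for $e^{iP\mathcal L}$, the averages of their translates converge in norm to $\langle\Omega,\Psi\rangle\rho_R$. So the averaged translates of any normal state on $\mathcal M_R$ converge in norm to $\rho_R$. This proves the claim for $\rho_0$.

If $B$ is a finite sum of operators $a\otimes W(f)$, then $\|[B,W(h_t)]\|\to0$. Hence the claim holds for $\rho_0(B^*\cdot B)$. These states are norm dense among normal states. ∎

**Lemma 6.** *There is an integrable function $m$ on $[2,\infty)$ with the following property. For all $\alpha$, $r\le0$ and $L\ge2$, some $k\in\mathfrak k$ satisfies*
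$$\|k\|+\int_{-\infty}^0|F_k|+\int_L^\infty|F_{g_{\alpha,r}}-F_k|\le m(L+|r|).$$

*Proof.* Put $x=L+|r|$. In the first case of (M), take $k=0$. The left side is at most $\int_x^\infty|\chi|$, with $\chi$ the block of that reservoir, and this is integrable in $x$.

In the second case, let $F_0(t)=\vartheta(t/L)\chi(t+|r|)$, where $\vartheta$ is smooth, equal to $0$ below $1/2$ and to $1$ above $1$. Then $\|F_0\|_1\le Cx^{-s}$ and $\|F_0'\|_1\le Cx^{-1-s}$. Choose a real Schwartz function $\zeta$ with $\int\zeta=1$, such that $J(|\omega|)\ge c|\omega|^s$ on the support of $\hat\zeta$. Put $F=\zeta*F_0$, so that $\|F-F_0\|_1\le Cx^{-1-s}$.

Define $k=b(\omega)g_\alpha\oplus0$ by $\bar b=i\hat F/(\pi J\sqrt{1+\varrho})$, where $\hat F(\omega)=\int Fe^{-i\omega t}dt$. Then $F_k=F$. Since $1+\varrho\ge1/(\beta\omega)$,
$$\|k\|^2\le C\int_0^\infty\omega^{1-s}\min\big(x^{-2s},x^{-2-2s}\omega^{-2}\big)\,d\omega\le Cx^{-2-s}.$$
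So the left side is at most $Cx^{-1-s/2}$. ∎

## 4. Controls

For continuous $F:\mathbb R\to\mathbb R^n$, let $U^F$ be the propagator of $\mathbf H(t)+G\cdot F(t)$. Then
$$UW(h)=W(h)U^{F_h},\qquad\|U_I^F-U_I^{F'}\|\le\int_I|F-F'|.\tag{4}$$

Let $\mathfrak B=\{\chi*v:v\in C_c^\infty(\mathbb R;\mathbb R^n)\}$. Its elements are integrable and vanish at infinity, and $\mathfrak B$ is closed under differentiation. Every element is produced by a displacement: $\chi*v=F_h$ for $h=\sum_\gamma\int v_\gamma(t)g_{\gamma,t}\,dt$.

**Lemma 7.** *Under (N), the restrictions of $\mathfrak B$ to any compact interval $I$ are dense in $C^1(I;\mathbb R^n)$.*

*Proof.* An annihilating functional is a compactly supported distribution $\mu$. Since $\chi(-t)^T=-\chi(t)$, it satisfies $\chi*\mu=0$. By (N), every mollification of $\mu$ vanishes. ∎

We have no control over the size of these approximants outside $I$. This is why we need estimates that are uniform in $B_0$.

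Let $K\subset U(d)$ be the closed group generated by the $e^{-i\theta G_\alpha}$. The average $EX=\int_Kq^*Xq\,dq$ is the trace-preserving conditional expectation of $M_d$ onto $\mathcal C=\{G_1,\dots,G_n\}'$. We extend it to $\mathcal M$ by the same formula. Invariance of Haar measure gives
$$E[G_\alpha,X]=0.\tag{5}$$

The matrices $\bar G_\alpha=EG_\alpha$ commute with both $K$ and $\mathcal C$. Let $\Sigma\subset\mathbb R^n$ be their joint spectrum, and let $\Pi_a$, $a\in\Sigma$, be the joint spectral projections. Put $\bar H=EH$. The *frozen* propagator $\bar U$ is generated by $\bar H(t)+\bar G\cdot\xi(t)$. It commutes with $K$.

We must also keep track of the integral of a control. Let $\tilde K\subset K\times\mathbb R^n$ be the closed group generated by the pairs $(e^{-i\theta G_\alpha},\theta e_\alpha)$, where $e_\alpha$ is the standard basis. Let $K_0=\{y:(y,0)\in\tilde K\}$, a compact group.

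**Lemma 8.** *(a) For $\theta\in\mathbb R^n$ we have $(e^{-i\theta\cdot\bar G},\theta)\in\tilde K$. Moreover, $\sum_a\int_{K_0}y^*\Pi_aX\Pi_ay\,dy=EX$.*

*Now fix a compact interval $I$, a finite set of continuous controls $F$, and $\varepsilon>0$.*

*(b) Given finitely many $(q_j,\theta_j)\in\tilde K$ and times $t_j\in I$, there is $F_*\in C_c^\infty(\operatorname{int}I)$ with $\int F_*=\sum\theta_j$ such that each $U_I^{F+F_*}$ is within distance $\varepsilon$ of $U_I^F$ with the kicks $q_j$ inserted at the times $t_j$.*

*(c) There is $F_*\in C_c^\infty(\operatorname{int}I)$ such that $\operatorname{dist}\big(U_I^{F+F_*},\,\bar U_Ie^{-i\bar G\cdot\int_IF}\big)<\varepsilon$ for each $F$.*

*Proof.* (a) The Lie algebra of $\tilde K$ contains $(-iq^*G_\alpha q,e_\alpha)$ for all $q\in K$, hence also the average $(-i\bar G_\alpha,e_\alpha)$. So $K_0$ contains $e^{-i\theta(G_\alpha-\bar G_\alpha)}$. A matrix therefore lies in $\mathcal C$ exactly when it commutes with $K_0$ and with all $\Pi_a$. The average over $K_0$ and the map $X\mapsto\sum\Pi_aX\Pi_a$ are commuting orthogonal projections onto these two commutants. Their product is $E$.

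(b) Approximate each $(q_j,\theta_j)$ by a finite product of generators. Replace each generator by a smooth pulse in channel $\alpha$ with integral $\theta$ and short duration $\delta$. By Duhamel's formula, the propagator over the pulse is within distance $O(\delta)$ of $e^{-i\theta G_\alpha}$. Correct the total integral by a bump of small $L^1$ norm, using (4).

(c) Choose finite products $q_1,\dots,q_p$ of the $e^{-i\theta G_\alpha}$ such that $p^{-1}\sum_lq_l^*\cdot q_l$ is within $\varepsilon'$ of $E$. Cut $I$ into cells of length $\delta$, and each cell into $p$ equal parts. Conjugate the propagator $U^F$ over the $l$th part by $q_l$.

Expand to first order, and use the uniform continuity of $H$, $F$ and $t\mapsto g_{\alpha,t}^\beta$. Over one cell, the kicked evolution is within distance $C_F\,\delta(\varepsilon'+o(1))$ of the propagator of $\bar H+\bar G\cdot(\xi+F)$, as $\delta\to0$. The latter propagator is $\bar Ue^{-i\bar G\cdot\int F}$. Sum over the cells and apply (b). ∎

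## 5. A random control that erases the system

**Proposition 9.** *Assume (I), and let $\varepsilon>0$. There are $\ell>0$, finitely many $F_i\in C_c^\infty((0,\ell);\mathbb R^n)$ with $\int F_i=0$, and probabilities $\pi_i$ with the following property. Put $Z_i=U^{F_i}(\ell,0)$. For every contraction $X\in\mathcal M$ and every $\psi\in\mathcal D$,*
$$\Big|\sum_i\pi_i\langle Z_i\psi,XZ_i\psi\rangle-\langle\psi,\operatorname{tr}_S(X)\psi\rangle\Big|\le(\varepsilon+C\ell\eta)\|\psi\|_*^2,$$
*where $\eta=\max_\alpha\sup_{0\le t\le\ell}\|[\xi_\alpha(t),EX]\|$.*

*Proof.* For a step length $\delta$, put $u_j=u(j\delta,(j-1)\delta)$ and $U_j=U(j\delta,(j-1)\delta)$. Define
$$T_jX=E(u_j^*Xu_j),\qquad\mathcal T_jX=E(U_j^*XU_j).$$

**Step 1: the isolated system.** By finite dimensionality, there is a multiple $P_0$ of $P$ such that the times $t\in[0,P_0]$ suffice in (I). Take $\delta=P_0/p$.

Let $X\in\mathcal C$ be traceless, with Hilbert–Schmidt norm $\|X\|_2=1$, and put $X_j=T_{j+1}\cdots T_pX$. As $p\to\infty$, $X_j-\bar X(j\delta)\to0$ uniformly, where $\bar X'=-i[\bar H,\bar X]$ and $\bar X(P_0)=X$. Since $E$ is an orthogonal projection,
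$$1-\|X_0\|_2^2=\sum_{j=1}^p\|(1-E)(u_j^*X_ju_j)\|_2^2=\delta\Big(\int_0^{P_0}\|[H-\bar H,\bar X]\|_2^2\,dt+o(1)\Big),$$
uniformly in $X$.

If the integral vanished, we would have $\bar X(t)=u(t)\bar X(0)u(t)^*\in\mathcal C$ on $[0,P_0]$. Then $\bar X(0)$ would be a traceless scalar of norm one, which is impossible. By compactness, $\|X_0\|_2\le1-c\delta$ for all large $p$, with $c>0$ independent of $X$.

Call $Mp^2$ consecutive steps a *block*. It follows that the product of the $T_j$ over a block is within $Ce^{-c'M}$ of $\operatorname{tr}(\cdot)1$ on $\mathcal C$. Since $\mathcal C$ is finite dimensional, the same bound holds on $\mathcal C\otimes\mathcal M_R$ with another $C$.

We use $R$ blocks, so there are $N=RMp^2$ steps and $\ell=N\delta$. For fixed $R$ and $M$, we have $N\delta^3\to0$ as $p\to\infty$.

**Step 2: the reservoirs enter only at third order.** Let $X\in\mathcal C\otimes\mathcal M_R$ be a contraction with $\|[\xi_\alpha(t),X]\|\le\eta$ on $[0,\ell]$. We claim that
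$$|\langle\psi,(\mathcal T_jX-T_jX)\psi\rangle|\le C(\delta^3+\delta\eta)\|\psi\|_*^2.\tag{6}$$
Iterate $U(t,s)=1-i\int_s^tU(t,r)\mathbf H(r)\,dr$ three times. This gives, with integrals over the $j$th step,
$$U_j^*XU_j=X+i\int[\mathbf H(t),X]\,dt-\iint_{s<t}[\mathbf H(s),[\mathbf H(t),X]]\,ds\,dt,$$
up to a form bounded by $C\delta^3\|\psi\|_*^2$.

Since $X$ commutes with $G$, we have $[\mathbf H(t),X]=D(t)+O(\eta)$ in norm, where $D(t)=[H(t),X]$. Next,
$$[\mathbf H(s),D]=[H(s),D]+\sum_\alpha[G_\alpha,D]\,\xi_\alpha(s)+O(\eta).$$
By (5), $E$ annihilates the middle term. What remains is the second-order expansion of $T_jX$. Since $\|q\psi\|_*=\|\psi\|_*$ for $q\in K$, applying $E$ preserves the error bounds. This proves (6).

The maps $T_j$ preserve the hypotheses on $X$. The products $\mathcal T_1\cdots\mathcal T_{j-1}$ are averages of conjugations by evolutions. By (2) and telescoping,
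$$|\langle\psi,(\mathcal T_1\cdots\mathcal T_NX-T_1\cdots T_NX)\psi\rangle|\le C(N\delta^3+\ell\eta)\|\psi\|_*^2.\tag{7}$$
The same proof allows maps $X\mapsto QXQ$, with $Q\in\mathcal C$ a projection, to be inserted at the same places in both products.

**Step 3: random kicks with zero total integral.** Take the following variables, all independent. Let $y_0,\dots,y_N$ be Haar distributed in $K_0$. Let $\theta_1,\dots,\theta_N\in\mathbb R^n$ have a characteristic function that vanishes at all nonzero points of $(\Sigma-\Sigma)-(\Sigma-\Sigma)$; a sufficiently dilated Fejér density will do. Put
$$\theta_0=-\sum_{j\ge1}\theta_j,\qquad q_j=y_je^{-i\theta_j\cdot\bar G},\qquad Z=q_NU_N\cdots q_1U_1q_0.$$
For a path $a\in\Sigma^{N+1}$ let
$$\psi_a=\Pi_{a_N}y_NU_N\cdots\Pi_{a_1}y_1U_1\Pi_{a_0}y_0\psi.$$
Then $\sum_a\|\psi_a\|^2=\|\psi\|^2$, and $Z\psi=\sum_a\exp\big(-i\sum_{j\ge1}\theta_j\cdot(a_j-a_0)\big)\psi_a$. After averaging over the $\theta_j$, two paths interfere only if they differ by a constant:
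$$\mathbb E\langle Z\psi,XZ\psi\rangle=\sum_{b\in\Sigma-\Sigma}\mathbb E\sum_{a\in A_b}\langle\psi_{a+b},X\psi_a\rangle,$$
where $A_b=\{a:a_j+b\in\Sigma\text{ for all }j\}$.

By Lemma 8(a), the term $b=0$ is $\langle\psi,\mathcal T_1\cdots\mathcal T_N(EX)\psi\rangle$. By (7) and Step 1, it differs from $\langle\psi,\operatorname{tr}_S(X)\psi\rangle$ by at most
$$C(e^{-c'M}+N\delta^3+\ell\eta)\|\psi\|_*^2.$$

For $b\ne0$, put $Q=\sum_{a\in\Sigma,\,a+b\in\Sigma}\Pi_a$. Since $\Sigma$ is finite, $Q\ne1$, so $\operatorname{tr}Q\le1-1/d$. By Cauchy–Schwarz, the term $b$ has modulus at most $\|\psi\|w_b^{1/2}$, where $w_b=\mathbb E\sum_{a\in A_b}\|\psi_a\|^2$.

Keeping the constraint $a_j+b\in\Sigma$ only at the ends of blocks increases this sum. If $\mathcal T^{(r)}$ is the product over the $r$th block, we obtain
$$w_b\le\big\langle\psi,\mathcal T^{(1)}\big(Q\,\mathcal T^{(2)}(\cdots Q\,\mathcal T^{(R)}(Q)\,Q\cdots)\,Q\big)\psi\big\rangle.$$
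Apply (7) with $\eta=0$, and then Step 1 to each block:
$$w_b\le\big((1-1/d)^R+CRe^{-c'M}+CN\delta^3\big)\|\psi\|_*^2.$$
Choose $R$, then $M$, then $p$ large. This proves the estimate for the random evolution $Z$.

**Step 4: smooth controls.** The operator $Z$ is norm continuous in $(q_0,\dots,q_N)\in K^{N+1}$. With arbitrarily small error, we may therefore replace its law by one carried by finitely many of its values. For each value, $(q_j,\theta_j)\in\tilde K$ and $\sum\theta_j=0$. Lemma 8(b) supplies the $F_i$. ∎

## 6. Proof of Theorem 1

We first realize the erasing control by displacements of the reservoirs.

**Proposition 10.** *Assume (N) and (I). Let $A\in\mathcal O_0$ be a contraction and let $\varepsilon>0$. There are finitely many $h_i\in\mathfrak d$, probabilities $\pi_i$, numbers $L,t_1>0$, and contractions $Y(t)\in\mathcal M_R$ such that, for all $t\ge t_1$, $t_0\le-L$, $k\in\mathfrak k$ and $\psi\in\mathcal D$,*
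$$\|[\Phi(k),Y(t)]\|\le2\int_L^\infty|F_k|+p_t(k),\tag{8}$$
$$\Big|\sum_i\pi_i\big\langle W(h_i)\psi,\,U(t,t_0)^*A_tU(t,t_0)W(h_i)\psi\big\rangle-\langle\psi,Y(t)\psi\rangle\Big|\le\varepsilon\|(\mathbf N+1)^{3/2}\psi\|^2.\tag{9}$$

*Proof.* It suffices to obtain (9) with $C\varepsilon$ in place of $\varepsilon$. Take $\ell,F_i,\pi_i$ from Proposition 9.

**Choice of the displacements.** The primitives $\int_0^tF_i$ vanish at $0$ and $\ell$. By Lemma 7, choose $\Theta_i\in\mathfrak B$ with
$$\int_0^\ell|\Theta_i'-F_i|+|\Theta_i(0)|+|\Theta_i(\ell)|<\varepsilon.$$
Let $I=[-L,\ell+L]$, with $L\ge2$ so large that, for all $i$,
$$\int_{\mathbb R\setminus I}|\Theta_i'|<\varepsilon,\qquad\ell\int_L^\infty|\chi|<\varepsilon,\qquad(1+C_A)\int_L^\infty m<\varepsilon.\tag{10}$$
The integrals of $\Theta_i'$ over $[-L,0]$ and over $[\ell,\ell+L]$ then have size less than $2\varepsilon$.

Apply Lemma 8(c) on these two intervals to the family $\{\Theta_i'\}$. This gives one freezing control $F_*$, which we set to zero on $[0,\ell]$. By Lemma 7, choose $\tilde F\in\mathfrak B$ with $\int_I|\tilde F-F_*|<\varepsilon$. Finally, choose $h_i$ with $F_{h_i}=\tilde F+\Theta_i'$.

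For $t\ge\ell+L$ and $t_0\le-L$, put
$$V_-=\bar U(0,-L)U^{\tilde F}(-L,t_0),\qquad\bar U_+=\bar U(\ell+L,\ell),\qquad V_+=U^{\tilde F}(t,\ell+L).$$
These evolutions do not depend on $i$. By (4) and the choices above,
$$\operatorname{dist}\big(U^{F_{h_i}}(t,t_0),\,V_+\bar U_+Z_iV_-\big)\le C\varepsilon.$$
Also, $\|W(h_i)^*A_tW(h_i)-A_t\|\le p_t(h_i^\beta)\to0$. So for large $t$, up to $C\varepsilon\|\psi\|_*^2$, the sum in (9) equals
$$\sum_i\pi_i\langle Z_iV_-\psi,XZ_iV_-\psi\rangle,\qquad X=\bar U_+^*V_+^*A_tV_+\bar U_+.\tag{11}$$
Define $Y=Y(t)=\operatorname{tr}_SX$. It does not depend on $t_0$.

**The future.** We have $EX=\bar U_+^*X'\bar U_+$, where $X'=E(V_+^*A_tV_+)$. The difference $\bar U_+\Phi(k)\bar U_+^*-\Phi(k)$ is a linear combination of the $\bar G_\alpha$, so it commutes with $X'$. By (2),
$$\|[\Phi(k),EX]\|=\|[\Phi(k),X']\|\le2\int_{\ell+L}^\infty|F_k|+p_t(k).$$
This implies (8), since $Y=\operatorname{tr}_SEX$. It also shows that the number $\eta$ in Proposition 9 is at most $2\int_L^\infty|\chi|+o(1)$ as $t\to\infty$. By that proposition, (2) and (10), the sum (11) is within $C\varepsilon\|\psi\|_*^2$ of $\langle V_-\psi,YV_-\psi\rangle$ for large $t$.

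**The past.** Let $\psi(r)$, $t_0\le r\le0$, be the trajectory of $\psi$ under $V_-$. Since $Y$ commutes with matrices,
$$\frac d{dr}\langle\psi(r),Y\psi(r)\rangle=i\sum_\alpha\langle\psi(r),B_\alpha(r)[\xi_\alpha(r),Y]\psi(r)\rangle,$$
where $B_\alpha$ is $G_\alpha$ or $\bar G_\alpha$. Take $k$ from Lemma 6 and split $\xi_\alpha(r)=\Phi(g_{\alpha,r}^\beta-k)+\Phi(k)$.

Estimate the first part by (8) and (3). The second part contributes at most $2\|\psi\|\|\Phi(k)\psi(r)\|$, and (2) gives
$$\|\Phi(k)\psi(r)\|\le\sqrt2\|k\|\|(\mathbf N+1)^{1/2}\psi\|+\|\psi\|\int_{-\infty}^0|F_k|.$$
The derivative therefore has modulus at most
$$C\sum_\alpha\big((1+C_A)\,m(L+|r|)+p_t(g_{\alpha,r}^\beta)\big)\|(\mathbf N+1)^{1/2}\psi\|^2.$$
Integrate over $r\le0$, using (10) and (3). For large $t$, uniformly in $t_0$, we may replace $\langle V_-\psi,YV_-\psi\rangle$ by $\langle\psi,Y\psi\rangle$ with an error of the required size. ∎

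**Proof of Theorem 1(a).** Let $A\in\mathcal O_0$ be a contraction. For a unit vector $\psi\in\mathcal D$, put
$$a_\psi(t,t_0)=\langle\psi,U(t,t_0)^*A_tU(t,t_0)\psi\rangle.$$
Translate (9) by a time $jP\ge L$. It then holds for $t_0\le0$ and $t\ge t_1+jP$, with $h_i$ replaced by $(h_i)_{jP}$ and $Y(t)$ by $Y_j(t)=Y(t-jP)_{jP}$. Average over $N<j\le2N$. By Lemma 5, for large $N$ and all $t\ge t_1+2NP$,
$$\sup_{t_0\le0}\Big|a_\psi(t,t_0)-\frac1N\sum_{j=N+1}^{2N}\langle\psi,Y_j(t)\psi\rangle\Big|\le\varepsilon\big(1+\|(\mathbf N+1)^{3/2}\psi\|^2\big).$$

For $f\in\mathfrak d_1$, (8) gives
$$\|[W(f),Y_j(t)]\|\le2\int_{jP}^\infty|F_f|+p_t(f^\beta).$$
This tends to zero as $j\to\infty$, uniformly in $t\ge t_1+jP$. By Lemma 4, every weak cluster point of the $Y_j(t)$ in this limit lies in the centre of $\mathcal M_R$, and so is a scalar. Hence the expectations of $Y_j(t)$ in any two unit vectors differ by $o(1)$ as $j\to\infty$, uniformly in $t$.

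Since $\varepsilon$ is arbitrary, any two unit vectors $\psi,\psi'\in\mathcal D$ satisfy
$$\lim_{t\to\infty}\ \sup_{t_0,t_0'\le0}|a_\psi(t,t_0)-a_{\psi'}(t,t_0')|=0.\tag{12}$$

If $r\ge0$ is a period of $H$, then $a_{\Omega_0}(t,-r)=\rho_0(\tau^{t+r}A)$. By (12), the limit $\rho_+(A)=\lim_j\rho_0(\tau^{jP}A)$ exists. It defines a $\tau^P$-invariant state on $\mathcal O$.

In (12), take $t_0=0$, $\psi'=\Omega_0$ and $t_0'=-jP\to-\infty$. This gives the claim for the vector state of $\psi$. Such states are norm dense among normal states, and $\mathcal O_0$ is dense in $\mathcal O$, so the claim holds in general. If $H$ is constant, every $r$ is a period, and (12) shows that $\rho_0(\tau^tA)$ itself converges.

**Proof of (b).** Taking $\rho=\rho_\beta$ in (a) shows that $\rho_+=\rho_\beta$ on $\mathcal O$. Let $\Omega_\beta$ be the cyclic and separating vector of $\rho_\beta$. The states $\rho$ given by unit vectors $B'\Omega_\beta$, with $B'\in\mathcal M'$, are norm dense. For such a state and all $t$,
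$$|\rho(\tau^t(A-A'))|\le\|B'\|\,\|(A-A')\Omega_\beta\|.$$
By Lemma 4, $\mathcal O$ is strongly dense in $\mathcal M$. So convergence extends to all $A\in\mathcal M$.

**Proof of (c).** Let $Q\ne0,1$ be a projection in the commutant in (I). Then $Q(t)=u(t)Qu(t)^*$ commutes with every $G_\alpha$. Differentiation gives $U(t,0)^*Q(t)U(t,0)=Q$. Product states supported in $Q$ and $1-Q$ therefore remain supported in $Q(t)$ and $1-Q(t)$. ∎

## 7. Proof of Theorem 2

We represent the reduced dynamics by a quasi-compact operator, and then use Theorem 1 to control the contribution of its peripheral spectrum.

**An auxiliary evolution.** Apply Wick's theorem to the Dyson series of the reduced density matrix. A contraction between times $t>s$ contributes $\sum_ic_i(t-s)R_i(t)R_i'(s)$, a finite sum. Here $R_i$ acts at time $t$ and $R_i'$ at time $s$, and the triples $(c_i,R_i,R_i')$ are
$$\big(C_{\alpha\gamma},\ -[G_\alpha,\cdot],\ x\mapsto G_\gamma x\big)\qquad\text{and}\qquad\big(\overline{C_{\alpha\gamma}},\ [G_\alpha,\cdot],\ x\mapsto xG_\gamma\big).$$

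The second derivatives of the $c_i$ are bounded, since $g_\alpha\in\operatorname{Dom}\omega$. By (E) and Landau's inequality, the first derivatives decay exponentially. For small $\kappa>0$, the function $e^{\kappa t}c_i(t)$ therefore lies in $H^1(\mathbb R)$, so it is the Fourier transform of an integrable function. Hence
$$c_i(t)=\langle v_i,e^{-t(iz+\kappa)}v_i'\rangle,$$
with $v_i,v_i'$ in the $i$th summand of $\mathfrak l=\bigoplus_iL^2(\mathbb R,dz)$.

On the Hilbert space $M_d\otimes\Gamma(\mathfrak l)$, let $S(t,s)$, $t\ge s$, be generated by
$$-i[H(t),\cdot]-i\,d\Gamma(z)-\kappa\mathbf N+\sum_i\big(R_i\otimes a(v_i)+R_i'\otimes a^*(v_i')\big).$$
We define it by the Dyson series in the last term. For creation and annihilation operators, $\|a^\#(v)e^{-\kappa r\mathbf N}\|\le C\|v\|(1+r^{-1/2})$. On a bounded time interval, the $p$th term therefore has norm at most $C^p/\Gamma(1+p/2)$. The series converges in operator norm, and its sum is norm continuous in the vectors. This remains true for time-dependent vectors, with the supremum norm.

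The vacuum-to-vacuum block of $S(t,0)$ is the reduced dynamics, because both have the same absolutely convergent Wick expansion. The identity persists when finitely many linear maps on $M_d$ are inserted at intermediate times. Each such map is a sum of products of left and right multiplications. Since $U$ is unitary, a vacuum block with a fixed list of insertions is bounded uniformly in all the times.

Now take a matrix element of $S(t,0)$ between two vectors of the form $x\otimes a^*(w_1)\cdots a^*(w_p)\Omega$. Each external creation or annihilation operator is contracted in one of two ways:

- with another external operator, which gives a bounded factor;
- with a vertex at a time $r$, which gives an insertion with weight $O(e^{-\kappa r})$ or $O(e^{-\kappa(t-r)})$.

The remaining contractions sum to a vacuum block with these insertions. The weights are integrable in $r$, so **these matrix elements are bounded uniformly in $t$**.

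**The essential norm.** We claim that
$$\|S(t,0)\|_{\rm ess}\le e^{-\kappa t}\|S(t,0)\|.\tag{13}$$
Remove the unitary factor $e^{-it\,d\Gamma(z)}$ by passing to the interaction picture. The vectors become $e^{irz}v_i$ and $e^{irz}v_i'$, $0\le r\le t$, and they form a compact set. Replace them by their images under a finite-rank orthogonal projection $\Pi$. The resulting propagators $S_\Pi$ converge in norm as $\Pi\uparrow1$.

Under $\Gamma(\mathfrak l)=\Gamma(\Pi\mathfrak l)\otimes\Gamma(\Pi^\perp\mathfrak l)$, we have $S_\Pi=S_\Pi^0\otimes e^{-\kappa t\mathbf N}$. The operator $S_\Pi^0$ is compact by its Dyson series, because $e^{-\kappa r\mathbf N}$ is compact on $\Gamma(\Pi\mathfrak l)$ for $r>0$. Subtracting the compact operator $S_\Pi^0\otimes|\Omega\rangle\langle\Omega|$ from $S_\Pi$ leaves norm $e^{-\kappa t}\|S_\Pi\|$. Letting $\Pi\uparrow1$ proves (13).

**The spectrum.** Put $S=S(P,0)$. Applying (13) to $S^j=S(jP,0)$ gives $r_{\rm ess}(S)\le e^{-\kappa P}r(S)$ for the essential and ordinary spectral radii.

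If $r(S)>1$, the resolvent would have a pole of modulus $r(S)$. But the matrix elements of $S^j$ on a total set are bounded in $j$, so the corresponding matrix elements of the resolvent are analytic outside the unit disc. This excludes such a pole. Hence $r(S)\le1$ and $r_{\rm ess}(S)<1$. It follows that
$$S^j=\sum_{|\zeta|=1}\zeta^j\,\mathcal P_\zeta(j)+O(e^{-cj}),\tag{14}$$
a finite sum with operator-valued polynomials $\mathcal P_\zeta$. In particular, $\|S(s+r,s)\|\le C(1+r)^D$ for some $D$.

**Conclusion.** For contractions $a,b\in M_d$ and $r,s\ge0$, the correlation $\rho(\tau^{s+r}(a)\tau^s(b))$ is a matrix element of $S(s+r,s)\,b\,S(s,0)$. Write $s=jP+s'$ with $0\le s'<P$, and insert (14). For fixed $r$ and $s'$, the correlation converges as $j\to\infty$ by Theorem 1. A convergent sequence of the form $\sum_{|\zeta|=1}\zeta^jp_\zeta(j)$, with polynomials $p_\zeta$, is constant. Therefore
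$$\big|(\rho-\rho_+)\big(\tau^{s+r}(a)\tau^s(b)\big)\big|\le C(1+r)^De^{-cs}.\tag{15}$$
Taking $r=0$ and $b=1$ proves the first claim.

Contracting $\dot\xi_\alpha(t)$ in the definition of the current gives
$$\mathcal J_j(t)=-2\operatorname{Im}\sum_{\alpha:\,g_\alpha\in\mathfrak h_j}\sum_\gamma\int_0^t\dot C_{\alpha\gamma}(r)\,\rho\big(\tau^t(G_\alpha)\tau^{t-r}(G_\gamma)\big)\,dr.$$
Replace $\rho$ by $\rho_+$ and the upper limit by $\infty$. The result is periodic in $t$. By (15) and the decay of $\dot C$, the error is exponentially small. ∎

## 8. Proof of Theorem 3

The modular operator of $\Omega_0$ is $e^{-\sum\beta_j\mathcal L_j}$. The relative entropy therefore obeys the entropy balance
$$0\le\operatorname{Ent}(\rho_0\circ\tau^t\,\|\,\rho_0)=\sum_j\beta_j\langle U(t,0)\Omega_0,\mathcal L_jU(t,0)\Omega_0\rangle=\sum_j\beta_j\int_0^t\mathcal J_j.$$
The last equality follows by differentiating $e^{ir\mathcal L_j}U(t,0)\Omega_0$ at $r=0$. Thus $\sum\beta_jQ_j\ge0$.

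Suppose that $\sum\beta_jQ_j=0$. By Theorem 2, the relative entropy is bounded in $t$. Its sublevel sets are convex, weakly compact sets of normal states [19, Ch. 5]. The Cesàro means of $\rho_0\circ\tau^{lP}$, $l\in\mathbb N$, therefore have a normal, $\tau^P$-invariant cluster point $\nu$. We derive a contradiction. Write $\|X\|_\nu=\nu(X^*X)^{1/2}$.

**Step 1: three tools.**

*(i) For $X\in\mathcal M$ and $h\in\mathfrak d$, $[X,W(h_t)]\to0$ strongly as $|t|\to\infty$.*

It suffices to test on $\Omega_0$. Choose $B'\in\mathcal M'$ with $\|W(h)\Omega_0-B'\Omega_0\|<\varepsilon$. If $X'\in\mathcal M$ and $\|X'\|\le\|X\|$, then for all $t$,
$$\|(X-X')W(h_t)\Omega_0\|\le2\varepsilon\|X\|+\|B'\|\|(X-X')\Omega_0\|.$$
By Kaplansky's theorem we may thus replace $X$ by a finite sum of operators $a\otimes W(f)$. For these the commutator tends to zero in norm.

*(ii) Scattering operators.* Put $\mathbf G(t)=\tau^t(G)$. For $F\in L^1$, let $\mathcal S(F)$ be the time-ordered exponential of $-i\int F\cdot\mathbf G$. It is norm continuous in $F$. For $h\in\mathfrak d_1$, put
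$$W^t(h)=U(t,0)^*W(h)U(t,0)=\tau^t(W(h_{-t})).$$
By (4),
$$W^t(h)^*W^s(h)=\mathcal S(F_h1_{[s,t]})\qquad(s<t).\tag{16}$$
So the norm limits $W^\pm(h)$ exist as $t\to\pm\infty$, and $W^+(h)^*W^-(h)=\mathcal S(F_h)$.

Each $J_j$ is continuous and positive on $(0,\infty)$. Dividing by it, as in Lemma 6, shows that every real $F$ with $\hat F\in C_c^\infty(\mathbb R\setminus0)$ is of the form $F_h$. These functions are dense in $L_0^1=\{F\in L^1:\int F=0\}$.

Suppose $X$ commutes with $\mathcal S(F)$ for all compactly supported $F\in L_0^1$ in channel $j$. Then $X$ commutes with every $\mathbf G_j(t)$. Indeed, first order in $F$ shows that $X$ commutes with $\mathbf G_j(t)-\mathbf G_j(lP)$, and $\mathbf G_j(lP)$ converges weakly to a scalar by Theorem 1.

*(iii) Removing the reservoirs.* For $x\in M_d$, put $\Lambda_{t,s}x=(\operatorname{id}\otimes\rho_R)(U(t,s)xU(t,s)^*)$. Since the field has mean zero,
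$$\Lambda_{t,s}x=u(t,s)xu(t,s)^*+O(|t-s|^2\|x\|).$$
Products of these maps over finer and finer partitions therefore converge to conjugation by $u(t,s)$.

**Step 2: $\nu$ is faithful.** Its support projection $e$ is $\tau^P$-invariant. By (i),
$$\|[e,W^{lP}(h)]\|_\nu=\|[e,W(h_{-lP})]\|_\nu\to0\qquad(l\to\pm\infty).$$
Thus $[e,W^\pm(h)]e=0$. Using both $h$ and $-h$, we see that $e$ commutes with $W^\pm(h)$. By (ii), it commutes with all $\mathbf G_j(t)$. By (16), it then commutes with all $W^t(h)$.

Hence $e(t)=U(t,0)eU(t,0)^*$ commutes with $\mathcal M_R$ and with the $G_j$, so it is a matrix in $\mathcal C$. Moreover $e(t)=\Lambda_{t,s}e(s)$. By (iii), $e(t)=u(t)e(0)u(t)^*$, and (I) gives $e=1$.

**Step 3: couplings at different temperatures commute.** The modular group $\sigma_a$ of $\nu$ commutes with $\tau^P$. By Connes' cocycle theorem [20, Ch. VIII], there are unitaries $w_a\in\mathcal M$ such that
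$$\sigma_a(W(h))=w_aW(h^a)w_a^*,\qquad h^a=e^{-ia\beta\omega}h.$$
By (i) and the invariance of $\nu$, $\|\sigma_a(W^{lP}(h))-W^{lP}(h^a)\|_\nu\to0$ as $l\to\pm\infty$. So $\sigma_a(W^\pm(h))=W^\pm(h^a)$. By (ii), for all $F\in L_0^1$,
$$\sigma_a(\mathcal S(F))=\mathcal S(F^a),\qquad F_j^a(t)=F_j(t+\beta_ja).$$

Let $F,F'\in L_0^1$ be compactly supported, in channels $j$ and $k$ respectively, with $\beta_j\ne\beta_k$. For large $|a|$, the supports of $F^a$ and $F'^a$ are separated, and their order depends on the sign of $a$. So $\mathcal S(F^a+F'^a)$ factorizes, in opposite orders for the two signs. Applying $\sigma_{-a}$ gives
$$\mathcal S(F)\mathcal S(F')=\mathcal S(F+F')=\mathcal S(F')\mathcal S(F).$$
Using the last part of (ii) twice, we get $[\mathbf G_j(t),\mathbf G_k(s)]=0$ for all $t,s$.

**Step 4: passage to the isolated system.** Take $j,k$ as in the theorem. Write $\mathcal M_R=\mathcal R_1\otimes\mathcal R_2$, where $\mathcal R_1$ contains the reservoirs at inverse temperature $\beta_j$ and $\mathcal R_2$ the others. For $i=1,2$, let $\mathcal N_i$ be the von Neumann algebra generated by $\mathcal R_i$ and the $\mathbf G_l(t)$ of those reservoirs.

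By (16), $\mathcal N_i$ contains the corresponding $W^t(h)$ for all $t$. The algebras $\mathcal N_1$ and $\mathcal N_2$ commute. This follows from Step 3, from (16), and from the fact that $\mathbf G_l(t)$ commutes with every $W^t(h)$.

Consequently $\mathcal N(t)=U(t,0)\mathcal N_1U(t,0)^*$ satisfies
$$\mathcal R_1\subset\mathcal N(t)\subset M_d\otimes\mathcal R_1,\qquad G_j\in\mathcal N(t),\qquad G_k\in\mathcal A(t):=M_d\cap\mathcal N(t)'.$$
Let $x\in\mathcal A(s)$. Then $U(t,s)xU(t,s)^*$ commutes with $\mathcal N(t)$, so it lies in $M_d\otimes\mathcal R_2$. Taking the expectation over $\mathcal R_2$ preserves commutation with $\mathcal N(t)$. Thus $\Lambda_{t,s}\mathcal A(s)\subset\mathcal A(t)$.

By (iii), $u(t,s)G_ku(t,s)^*$ lies in $\mathcal A(t)$. It therefore commutes with $G_j$, for all $t$ and $s$. This contradicts the contact hypothesis. ∎

## References

1. W. K. Abou Salem, *Nonequilibrium quantum statistical mechanics and thermodynamics*, arXiv:math-ph/0601047.
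2. V. Jakšić, C.-A. Pillet, *On a model for quantum friction III*, Commun. Math. Phys. 178 (1996), 627.
3. V. Bach, J. Fröhlich, I. M. Sigal, *Return to equilibrium*, J. Math. Phys. 41 (2000), 3985.
4. J. Dereziński, V. Jakšić, *Return to equilibrium for Pauli–Fierz systems*, Ann. Henri Poincaré 4 (2003), 739.
5. J. Fröhlich, M. Merkli, *Another return of "return to equilibrium"*, Commun. Math. Phys. 251 (2004), 235.
6. W. De Roeck, A. Kupiainen, *"Return to equilibrium" for weakly coupled quantum systems: a simple polymer expansion*, Commun. Math. Phys. 305 (2011), 797.
7. J. Dereziński, V. Jakšić, C.-A. Pillet, *Miniatures on open quantum systems*, arXiv:2601.20373.
8. V. Jakšić, C.-A. Pillet, *Non-equilibrium steady states of finite quantum systems coupled to thermal reservoirs*, Commun. Math. Phys. 226 (2002), 131.
9. M. Merkli, M. Mück, I. M. Sigal, *Theory of non-equilibrium stationary states as a theory of resonances*, Ann. Henri Poincaré 8 (2007), 1539.
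10. M. Könenberg, M. Merkli, H. Song, *Ergodicity of the spin-boson model for arbitrary coupling strength*, Commun. Math. Phys. 336 (2015), 261.
11. J. S. Møller, *Fully coupled Pauli–Fierz systems at zero and positive temperature*, J. Math. Phys. 55 (2014), 075203.
12. S. Marcantoni, M. Merkli, *Ultrastrongly coupled open systems and fine grained time*, arXiv:2606.16634.
13. V. Jakšić, C.-A. Pillet, *Ergodic properties of classical dissipative systems I*, Acta Math. 181 (1998), 245.
14. J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet, *Entropy production in nonlinear, thermally driven Hamiltonian systems*, J. Stat. Phys. 95 (1999), 305.
15. L. Viola, E. Knill, S. Lloyd, *Dynamical decoupling of open quantum systems*, Phys. Rev. Lett. 82 (1999), 2417.
16. B. Misra, E. C. G. Sudarshan, *The Zeno's paradox in quantum theory*, J. Math. Phys. 18 (1977), 756.
17. Y. Tanimura, R. Kubo, *Time evolution of a quantum system in contact with a nearly Gaussian-Markoffian noise bath*, J. Phys. Soc. Jpn. 58 (1989), 101.
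18. J. Dereziński, V. Jakšić, C.-A. Pillet, *Perturbation theory of W\*-dynamics, Liouvilleans and KMS-states*, Rev. Math. Phys. 15 (2003), 447.
19. M. Ohya, D. Petz, *Quantum Entropy and Its Use*, Springer, 1993.
20. M. Takesaki, *Theory of Operator Algebras II*, Springer, 2003.
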